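\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=27mm,a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist[itemize,1]{label=\ensuremath{\diamond}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\re}{\mathrm e}
\newcommand{\ri}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\bc}{\mathbf c}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Real}{Re}
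\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[Stability of multiphase Benjamin--Ono waves]{Orbital Stability and Soliton Resolution for Periodic and Multiphase Waves in the Benjamin--Ono Equation under Localized Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the periodic traveling waves and the quasiperiodic multiphase waves of the Benjamin--Ono equation on the line under square-integrable perturbations. The classical conserved quantities are infinite in this setting. Following the approach of Bukieda, Gar\'enaux, and de Rijk to plane waves in the Klein--Gordon equation, we combine a conserved quantity for the perturbation with an amplitude-phase decomposition. This is made possible by a matrix Cayley transform that turns an $N$-phase wave into $N$ plane waves. We prove that every multiphase wave is orbitally stable, locally uniformly in space, with bounds that depend only on the $L^2$-norm of the perturbation. We also prove that, for large times, the solution resolves locally into phase shifts of the wave and explicit solitons traveling on it. The perturbation is smooth but may be arbitrarily large. No weighted decay and no arithmetic condition on the wave numbers are required.
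\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stability and long-time behavior of spatially extended waves in the Benjamin--Ono equation
\begin{equation}\label{e:BO}
u_t=\partial_x\big(|D|u-u^2\big),\qquad D=-\ri\partial_x,\qquad x,t\in\RR,\quad u(x,t)\in\RR,
\end{equation}
which models long internal waves in deep stratified fluids~\cite{Ben,Ono}. Its \emph{$N$-phase waves}~\cite{SI,DK} are parametrized by real numbers
\begin{equation}\label{e:edges}
\lambda_0<\mu_1<\lambda_1<\dots<\mu_N<\lambda_N,\qquad N\geq1,
\end{equation}
which determine the wave numbers, the frequencies, and the mean through
\[
k_j=\mu_j-\lambda_{j-1},\qquad \omega_j=\mu_j^2-\lambda_{j-1}^2,\qquad m=\sum_{j=1}^N\mu_j-\sum_{j=0}^N\lambda_j.
\]
To write them down, let $e_0,\dots,e_N$ be the standard basis of $\CC^{N+1}$ and put $\Lambda=\diag(\lambda_0,\dots,\lambda_N)$. By~\eqref{e:edges} there is a unit vector $c$ with positive entries such that
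\[
M(\zeta):=\frac{\prod_{j=1}^N(\mu_j-\zeta)}{\prod_{j=0}^N(\lambda_j-\zeta)}=c^\top w(\zeta),\qquad w(\zeta):=(\Lambda-\zeta)^{-1}c.
\]
For $\theta\in\RR^N$ we set
\[
v_j=\frac{w(\mu_j)}{|w(\mu_j)|},\qquad Y_0(\theta)=\sum_{j=1}^N\re^{\ri\theta_j}v_je_{j-1}^\top,\qquad G_0(\theta)=(I-Y_0(\theta))^{-1}.
\]
The $N$-phase wave with initial phase $\theta^0\in\RR^N$ is
\begin{equation}\label{e:wave}
V(x,t)=\cV(kx+\omega t+\theta^0),\qquad \cV(\theta)=m-2\Imag\,(k\cdot\nabla_\theta)\log\det(I-Y_0(\theta)).
\end{equation}
By Sylvester's identity, the determinant equals that of the $N\times N$ matrix with entries
\[
\delta_{ij}+\frac{c_{i-1}\re^{\ri\theta_i}}{\sqrt{M'(\mu_i)}\,(\mu_j-\lambda_{i-1})},
\]
so~\eqref{e:wave} is the formula of Dobrokhotov and Krichever~\cite{DK}. For $N=1$ we obtain
\[
\cV(\theta)=-\lambda_1+\frac{k(1-\varrho^2)}{1+2\varrho\cos\theta+\varrho^2},\qquad \varrho^2=\frac{\lambda_1-\mu_1}{\lambda_1-\lambda_0}.
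\]
These are Benjamin's periodic traveling waves~\cite{Ben}, and there are no other nonconstant ones~\cite{AT}. For $N\geq2$ the wave is in general only quasiperiodic in $x$.

Stability against \emph{periodic} perturbations is well understood. Angulo Pava and Natali~\cite{AN} proved co-periodic orbital stability of the traveling waves. The Birkhoff coordinates of G\'erard, Kappeler, and Topalov~\cite{GK,GKT} describe the flow on any fixed torus and give orbital stability at low regularity. The linearized problem about the periodic wave was solved by Spector and Miloh~\cite{SM}. None of this yields nonlinear stability against \emph{localized} perturbations, for which the solution is not periodic and has infinite mass and energy.

Few results of the latter kind are available for any Hamiltonian equation. Zhidkov~\cite{Zhi} treated plane waves in the nonlinear Schr\"odinger equation, and Bukieda, Gar\'enaux, and de Rijk~\cite{BGR} treated plane waves in the complex Klein--Gordon equation. Recently, Bukieda and de Rijk~\cite{BR} proved orbital stability of cnoidal waves in the Korteweg--de Vries (KdV) equation against small $H^2$-perturbations. Their method rests on Floquet--Bloch theory and on a simple neutral mode, so it does not reach multiphase waves. For rapidly decaying perturbations of finite-gap KdV solutions, long-time asymptotics were obtained by Riemann--Hilbert methods in~\cite{MT}. For~\eqref{e:BO} on the zero background, orbital stability of multisolitons is proved in~\cite{BKV}, and soliton resolution for sufficiently regular and decaying data in~\cite{GGM}. To our knowledge, both questions have been open for~\eqref{e:BO} on every nonconstant periodic or quasiperiodic background.

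\subsection{Goal, obstacles, and strategy}

We wish to control solutions with $u(0)=V(0)+q_0$, where $q_0$ is square integrable. We take the guiding idea from~\cite{BGR}. One looks for a conserved quantity that is finite for the perturbation, although the wave has infinite energy. Such a quantity cannot be coercive, because the phases may drift. In polar coordinates, however, it may still control the amplitude and the \emph{derivative} of the phase, and this suffices for stability on bounded intervals.

Equation~\eqref{e:BO} has no gauge symmetry, its waves are not monochromatic, and it is nonlocal. Hence both the energy and the polar coordinates have to be found. We obtain them from the Lax operator
\[
L_uf=Df-\Pi(uf),
\]
where $\Pi$ projects onto nonnegative frequencies. For bounded real $u$, this operator is self-adjoint on the Hardy space $L^2_+=\Pi L^2(\RR)$ with domain $L^2_+\cap H^1(\RR)$.

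The wave carries a vector $\Phi$ of $N+1$ bounded functions with $L_V\Phi=\Lambda\Phi$. We transport $\Phi(0)$ along the \emph{perturbed} flow and call the result $\phi(t)$. The residual $r=L_u\phi-\Lambda\phi$ is square integrable, and $\norm{r}_{L^2}^2$ is our conserved energy. The new coordinate is the matrix
\[
Y=I-\big(\Pi(\phi\phi^*)\big)^{-1}.
\]
For the unperturbed wave it equals $Y_0(kx+\omega t+\theta^0)$, which consists of $N$ plane waves. In general it has three properties. It solves a linear differential equation with constant coefficients, up to an error controlled by $r$. It is a holomorphic contraction in the upper half-plane, which forces the entries with negative frequency to be small. Finally, it is a partial isometry on the real line, which forces all but $N$ of the other entries to be small as well. The remaining $N$ entries are written in polar coordinates.

For the long-time behavior we use a vector-field identity, which is a weak form of G\'erard's explicit formula~\cite{Ger}. It shows that $r(t)$ disperses, except for its components along eigenfunctions of $L_{u(0)}$.

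\subsection{Main results}

We write $H^\infty=\bigcap_{s\geq0}H^s(\RR)$.

\begin{theorem}\label{t:main}
Fix numbers~\eqref{e:edges}. There is a constant $C>0$ with the following property. Let $\theta^0\in\RR^N$, let $q_0\in H^\infty$ be real, and put $E_0=\norm{q_0}_{L^2(\RR)}$. Then~\eqref{e:BO} has a unique global solution $u=V+q$ with $q\in C^1([0,\infty),H^\infty)$ and $q(0)=q_0$. The functions $u$ and $u_x$ are bounded on $\RR\times[0,\infty)$. Furthermore:
\begin{itemize}
\item \emph{(Bounds on phases and remainder)} For each $t\geq0$ there is $\theta(t)\in H^1_{\mathrm{loc}}(\RR,\RR^N)$ with
\begin{equation}\label{e:mod}
\norm{u(t)-\cV(\theta(t))}_{L^2(\RR)}+\norm{\partial_x\theta(t)-k}_{L^2(\RR)}\leq CE_0(1+E_0)^4.
\end{equation}
\item \emph{(Local orbital stability)} For all $t\geq0$, $x_*\in\RR$, and $R\geq1$,
\begin{equation}\label{e:orb}
\inf_{\vartheta\in\RR^N}\norm{u(t)-\cV(k\,\cdot+\vartheta)}_{L^2(x_*-R,x_*+R)}\leq CRE_0(1+E_0)^4.
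\end{equation}
\end{itemize}
\end{theorem}

To describe the behavior as $t\to\infty$, we introduce the union of the spectral gaps,
\[
\Gamma=(-\infty,\lambda_0)\cup\bigcup_{j=1}^N(\mu_j,\lambda_j).
\]
It is the set of real points at which $M$ is finite and positive. For $\nu\in\Gamma$, the profile of a soliton on the $N$-phase background is
\begin{equation}\label{e:soliton}
\cS_\nu(x;x_0,\vartheta)=\cV(kx+\vartheta)-2\Imag\partial_x\log\Big(x-x_0+\frac{\ri}{M(\nu)}\,w(\nu)^\top\big(G_0(kx+\vartheta)-\tfrac12I\big)w(\nu)\Big).
\end{equation}
For $N=1$, solutions of this type were studied in~\cite{CP} under the name of bright and dark breathers.

\begin{theorem}\label{t:res}
Let $u$ be as in Theorem~\ref{t:main}, and let $\cP$ be the set of eigenvalues of $L_{u(0)}$ in $\Gamma$. These eigenvalues are simple, and
\begin{equation}\label{e:LT}
\sum_{\nu\in\cP}\dist(\nu,\partial\Gamma)\leq CE_0^2.
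\end{equation}
There are functions $x_\nu\colon[0,\infty)\to\RR$, $\nu\in\cP$, with $x_\nu(t)/t\to-2\nu$ as $t\to\infty$, such that the following holds. Let $t_n\to\infty$ and $x_n\in\RR$, and let $u_\infty$ be a limit point of $u(x_n+\cdot,t_n)$ for locally uniform convergence.
\begin{itemize}
\item \emph{(Relaxation to the wave)} If $|x_n-x_\nu(t_n)|\to\infty$ for every $\nu\in\cP$, then $u_\infty=\cV(k\,\cdot+\vartheta)$ for some $\vartheta\in\RR^N$.
\item \emph{(Solitons)} If $x_n-x_\nu(t_n)$ is bounded for some $\nu\in\cP$, then $u_\infty=\cS_\nu(\cdot\,;x_0,\vartheta)$ for some $x_0\in\RR$ and $\vartheta\in\RR^N$.
\end{itemize}
\end{theorem}

Limit points exist because $u$ and $u_x$ are bounded. Every sequence $(x_n,t_n)$ has a subsequence of one of the two types, so the theorem lists all local limits of the solution.

\begin{remark}
The periodic wave with $N=1$ travels at speed $-(\lambda_0+\mu_1)$, and $\frac12(\lambda_0+\mu_1)\notin\Gamma$. Thus no soliton travels with the wave. For every $q_0$, however large, and every $R>0$, Theorem~\ref{t:res} gives
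\[
\lim_{t\to\infty}\,\inf_{\vartheta\in\RR}\,\sup_{|x|\leq R}\big|u(x-(\lambda_0+\mu_1)t,t)-\cV(kx+\vartheta)\big|=0.
\]
In its own frame, the orbit of the wave is therefore asymptotically stable.
\end{remark}

\subsection{Discussion and outlook}

For small $E_0$, the bounds~\eqref{e:mod} and~\eqref{e:orb} have the same form as those of~\cite{BR} for cnoidal waves. Here they hold for any number of phases, at the level of $L^2$, and without smallness. They are also complemented by an asymptotic statement. By~\eqref{e:LT}, a small perturbation can only create solitons whose speeds lie within $O(E_0^2)$ of the $2N+1$ values $-2\lambda_j$ and $-2\mu_j$.

Several ingredients come from earlier work. The Lax pair goes back to~\cite{Nak,BK}, and we use it in the form given by Killip, Laurens, and Vi\c{s}an~\cite{KLV}. On the torus, the representation $\Phi=(I-Y_0)^{-1}c$ corresponds to the inverse spectral formula of G\'erard and Kappeler~\cite{GK}. Measuring the distance to an isospectral torus by the defect in an algebraic identity is in the spirit of Damanik, Killip, and Simon~\cite{DKS}. Lemma~\ref{l:Wu} extends an identity of Wu~\cite{Wu} to multiphase backgrounds; see also~\cite{BKV}. The explicit formula of~\cite{Ger} was used to study long-time limits on the zero background in~\cite{GGM}.

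We do not obtain rates of convergence, and we do not show that the phases $\vartheta$ or the shifts $x_\nu(t)+2\nu t$ converge. We assume smoothness of $q_0$ in order to work with classical solutions, and do not discuss well-posedness for rough data. Backgrounds with infinitely many open gaps remain open, since our constants depend on the smallest gap.

\subsection{Organization}
In~\S\ref{s:lax} we set up the Lax pair and express the wave in the new coordinates. In~\S\ref{s:local} we construct local solutions and the conserved energy. The energy estimates are derived in~\S\ref{s:energy}, and Theorem~\ref{t:main} is proved in~\S\ref{s:proof}. Section~\ref{s:spec} analyzes the eigenfunctions of the Lax operator. Theorem~\ref{t:res} is proved in~\S\ref{s:res}.

\section{Lax pair and coordinate transformation}\label{s:lax}

Scalar operators act entrywise on vectors and matrices, and $*$ denotes the conjugate transpose. We write $H^s_+=H^s\cap L^2_+$, $\norm{\cdot}_p=\norm{\cdot}_{L^p(\RR)}$, and $\norm{f}_\ul=\sup_x\norm{f}_{L^2(x,x+1)}$. The Poisson integral of $f$ at $z=x+\ri y$, $y>0$, is denoted by $\mathsf P_z[f]$. A function in $L^2+L^\infty$ with nonnegative frequencies is identified with its Poisson integral, which is holomorphic. On such functions $D=-\partial_y$. Unless stated otherwise, constants implicit in $\lesssim$ depend only on the numbers~\eqref{e:edges}.

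Let $\cA$ be the algebra of functions $f_1(kx)+f_2(x)$ with $f_1\in C^\infty((\RR/2\pi\mathbb Z)^N)$ and $f_2\in H^\infty$. The two summands are uniquely determined as functions of $x$. Fourier multipliers act on the first summand term by term. We let $\Pi$ have the symbol $\mathbf 1_{[0,\infty)}$, so that $\Pi1=1$. Then $\cA_+=\Pi\cA$ and $\cA_-=(1-\Pi)\cA$ are subalgebras invariant under $D$, and $\overline{\cA_+}=\cA_-\oplus\CC$.

Write $T_hf=\Pi(hf)$. For real $u\in\cA$ with mean $m$, put $a=\Pi u$ and $b=u-a=\bar a-m$. On $\cA_+$ we define
\[
L_u=D-a-T_b,\qquad P_u=\ri\big(D^2-2aD-2DT_b\big).
\]

\begin{lemma}\label{l:lax}
The operator $P_u$ is skew-symmetric on $H^\infty_+$. With $h=\partial_x(|D|u-u^2)$ we have
\[
P_u1=0,\qquad P_ua=\Pi h,\qquad [P_u,L_u]=-T_h\quad\text{on }\cA_+.
\]
\end{lemma}

\begin{proof}
On $L^2_+$ the formal adjoint of $aD$ is $DT_b+mD$, which gives skew-symmetry. The first two identities follow from $\Pi b=0$ and $\Pi(u^2)=a^2+2T_ba$. Since $\cA_\pm$ are algebras, we have $T_{Db}T_b=T_{bDb}$ and $T_b\,a=T_{ab}$. Expanding the commutator, the terms of first order and the terms $\pm2aDT_b$ cancel. What remains is
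\[
-\ri[P_u,L_u]=-(D^2a)+T_{D^2b}+2a(Da)+2T_{bDb}+2[D,T_{ab}].
\]
Since $|D|u=Da-Db$, the right-hand side is $-T_{D(|D|u-u^2)}$.
\end{proof}

We now turn to the wave. Put
\[
\ell=c^\top\Lambda,\qquad A=\Lambda-c\ell=(I-cc^\top)\Lambda.
\]
Expanding $M$ at infinity gives $\ell c=-m$. Since $M(\mu_j)=0$ and $w(\zeta)^\top w(\zeta')=\frac{M(\zeta)-M(\zeta')}{\zeta-\zeta'}$, the vectors $v_1,\dots,v_N$ form an orthonormal basis of $c^\perp$. They satisfy $Av_j=\mu_jv_j$. Because $c^\top A=0$, the spectrum of $A$ is real.

\begin{lemma}\label{l:wave}
The matrix $G_0(\theta)$ is well-defined and smooth, and
\begin{equation}\label{e:V}
\cV(\theta)=-2\Real\big(\ell G_0(\theta)c\big)-m.
\end{equation}
The function $V$ solves~\eqref{e:BO}. The vector $\Phi=G_0(kx+\omega t+\theta^0)c$ has entries in $\cA_+$ and satisfies
\[
c^\top\Phi=1,\qquad L_V\Phi=\Lambda\Phi,\qquad \Phi_t=P_V\Phi.
\]
The mean of $\Phi$ is $c$, and the mean of $\Phi\Phi^*$ is $I$.
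\end{lemma}

\begin{proof}
Let $|\zeta_j|\leq1$ and suppose that $\xi=\sum_j\zeta_j\xi_{j-1}v_j$ for some $\xi\in\CC^{N+1}$. Comparing norms gives $\xi_N=0$ and $|\zeta_j\xi_{j-1}|=|\xi_{j-1}|$. Computing $\xi^*\Lambda\xi$ in the two bases yields
\[
\sum_j\lambda_{j-1}|\xi_{j-1}|^2=\sum_j\mu_j|\xi_{j-1}|^2,
\]
so $\xi=0$. Thus $I-\sum_j\zeta_jv_je_{j-1}^\top$ is invertible on the closed polydisk. From now on we evaluate at $\theta=kx+\omega t+\theta^0$. Then $G_0-I$ has only strictly positive frequencies.

From $c^\top Y_0=0$ and $I-Y_0Y_0^*=cc^\top$ we get $c^\top\Phi=1$ and $\Phi\Phi^*=G_0+G_0^*-I$. This gives the two means, as well as $\Pi(\Phi\Phi^*)=G_0$. The definitions of $k$ and $\omega$ give
\[
DY_0=AY_0-Y_0\Lambda,\qquad -\ri\partial_tY_0=A^2Y_0-Y_0\Lambda^2.
\]
Hence $D\log\det(I-Y_0)=-\tr(G_0DY_0)=\ell\Phi+m$, which is~\eqref{e:V}. Moreover,
\begin{align*}
DG_0&=\Lambda G_0-G_0A-G_0c\ell G_0,\\
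-\ri\partial_tG_0&=\Lambda^2G_0-G_0A^2-G_0(c\ell\Lambda+Ac\ell)G_0.
\end{align*}
For $u=V$ we have $a=-\ell\Phi$ and $b=-\Phi^*\Lambda c-m$. Therefore $h:=T_b\Phi=-G_0Ac$. The formula for $DG_0$ yields
\[
D\Phi=(\Lambda+a)\Phi+h,\qquad Da=-\ell\Lambda\Phi+a^2-\ell h,\qquad Dh=\Lambda h+G_0A^2c-\Phi\,\ell h.
\]
The first identity is $L_V\Phi=\Lambda\Phi$. Together, the three identities give
\[
-\ri P_V\Phi=(\Lambda-a)D\Phi+(Da)\Phi-Dh=\Lambda^2\Phi-G_0A^2c-\Phi\,\ell\Lambda\Phi-ah=-\ri\Phi_t.
\]
Multiplying by $-\ell$ gives $a_t=P_Va$. By Lemma~\ref{l:lax} and since $V$ is real, this is~\eqref{e:BO}.
\end{proof}

\section{Local existence analysis and energy}\label{s:local}

The perturbation $q=u-V$ has to solve
\begin{equation}\label{e:q}
q_t=\partial_x\big(|D|q-q^2-2Vq\big),\qquad q(0)=q_0.
\end{equation}

\begin{proposition}\label{p:local}
For real $q_0\in H^\infty$, problem~\eqref{e:q} has a unique maximal solution $q\in C^1([0,T),H^\infty)$. If $T<\infty$, then $\norm{q_x(t)}_\infty$ is unbounded. The equation $f_t=P_{u(t)}f$ has a unitary solution operator $S(t)\colon f(0)\mapsto f(t)$ on $L^2_+$. It is an isomorphism of each $H^n_+$, and
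\begin{equation}\label{e:inter}
L_{u(t)}S(t)=S(t)L_{u(0)}.
\end{equation}
\end{proposition}

\begin{proof}
The operator $\partial_x|D|$ is skew-adjoint, and all derivatives of $V$ are bounded. Hence the classical energy method~\cite{Ior} applies to~\eqref{e:q}, with the estimate
\[
\frac{\mathrm d}{\mathrm dt}\norm{q}_{H^n}^2\leq C_n\big(1+\norm{q_x}_\infty\big)\norm{q}_{H^n}^2.
\]
This gives the first two claims. The operators $-\ri P_{u(t)}$ are symmetric first-order perturbations of $D^2$. They are therefore self-adjoint on the fixed domain $H^2_+$, and they depend on $t$ in a $C^1$ way. Such a family generates a unitary propagator~\cite[\S X.12]{RS}. It preserves $H^n_+$ because $[D^n,P_u]$ has order $n$. Lemma~\ref{l:lax} gives $\partial_tL_u=[P_u,L_u]$, and hence~\eqref{e:inter}.
\end{proof}

The entries of $(P_u-P_V)\Phi$ lie in $H^\infty_+$. So we may define
\[
\phi(t)=\Phi(t)+\int_0^tS(t)S(t')^{-1}\big(P_{u(t')}-P_{V(t')}\big)\Phi(t')\dd t',\qquad r=L_u\phi-\Lambda\phi,\qquad G=\Pi(\phi\phi^*).
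\]
Then $\phi_t=P_u\phi$, and the entries of $\phi-\Phi$ and of $r$ lie in $H^\infty_+$.

\begin{lemma}\label{l:cons}
For $t\in[0,T)$ we have $c^\top\phi(t)=1$ and $r(t)=-S(t)\Pi(q_0\Phi(0))$. In particular, $\norm{L_u^nr}_2$ is conserved for each $n\geq0$, and $\norm{r(t)}_2\lesssim E_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:lax}, the function $c^\top\phi-1$ and the entries of $r$ solve $f_t=P_uf$ in $H^\infty_+$. By Lemma~\ref{l:wave}, their initial values are $0$ and $-\Pi(q_0\Phi(0))$. Now use~\eqref{e:inter}.
\end{proof}

We record the relations between $G$ and $r$ in a form that survives translations and local limits.

\begin{definition}\label{d:adm}
Let $G$ be a bounded holomorphic $(N+1)\times(N+1)$ matrix function on the upper half-plane with Lipschitz boundary values. Let $r\in(H^1_+)^{N+1}$, and put
\begin{equation}\label{e:defs}
\phi=Gc,\qquad s=c^\top r,\qquad u=-2\Real(\ell\phi+s)-m,\qquad g=-\ell(G-I)-\Pi(s\phi^*).
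\end{equation}
We call $(G,r)$ \emph{admissible}, with potential $u$, if on the real line
\begin{align}
&c^\top G=c^\top,\qquad G+G^*-I=\phi\phi^*,\label{e:alg}\\
&D\phi=(\Lambda+u)\phi-g^*+r,\label{e:phi}\\
&DG=[\Lambda,G]+\phi g+\Pi(r\phi^*-\phi r^*).\label{e:G}
\end{align}
\end{definition}

\begin{lemma}\label{l:adm}
For each $t\in[0,T)$, the pair $(G(t),r(t))$ is admissible with potential $u(t)$.
\end{lemma}

\begin{proof}
The means of $\phi$ and $\phi\phi^*$ are $c$ and $I$, and $c^\top\phi=1$. This gives $Gc=\phi$ and~\eqref{e:alg}. Multiplying $L_u\phi=\Lambda\phi+r$ by $c^\top$ gives $-a=\ell\phi+s$, which is the formula for $u$. Consequently,
\[
(1-\Pi)(u\phi)=(1-\Pi)(\bar a\phi)=-(G^*-I)\Lambda c-(1-\Pi)(\bar s\phi)=g^*,
\]
and~\eqref{e:phi} follows. Since $u$ is real, we obtain
\[
D(\phi\phi^*)=(D\phi)\phi^*-\phi(D\phi)^*=[\Lambda,\phi\phi^*]-g^*\phi^*+\phi g+r\phi^*-\phi r^*.
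\]
The entries of $g^*\phi^*$ lie in $\cA_-$, and those of $\phi g$ lie in $\cA_+$. Applying $\Pi$ yields~\eqref{e:G}.
\end{proof}

\section{Energy estimates}\label{s:energy}

In this section $(G,r)$ is any admissible pair, and $\delta=\norm{r}_2$. We first linearize~\eqref{e:G}.

\begin{lemma}\label{l:cayley}
The matrix $G$ is invertible on the closed upper half-plane. Put $X=G^{-1}$ and $Y=I-X$. Then $Y$ has operator norm at most $1$, $c^\top Y=0$, and
\begin{equation}\label{e:Y}
DY=AY-Y\Lambda+F,\qquad F=X\,\Pi(r\phi^*-\phi r^*)\,X-c\,\Pi(s\phi^*)\,X.
\end{equation}
For $1\leq i\leq N$ and $0\leq j\leq N$, the entries $Y_{ij}=v_i^\top Ye_j$ and $F_{ij}=v_i^\top Fe_j$ satisfy
\begin{equation}\label{e:Yij}
(D-\mu_i+\lambda_j)Y_{ij}=F_{ij}.
\end{equation}
On the real line, with $\sigma=\big(\sum_i\sum_{j\geq i}|Y_{ij}|^2\big)^{1/2}$, we have for each $i$
\begin{equation}\label{e:tri}
1-|Y_{i,i-1}|+\sum_{j\neq i-1}|Y_{ij}|\lesssim\sigma.
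\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{e:alg},
\begin{equation}\label{e:pos}
G(z)+G(z)^*-I=\mathsf P_z[\phi\phi^*]\geq0.
\end{equation}
So $G$ is invertible, and $I-YY^*=X(G+G^*-I)X^*\geq0$. From $c^\top G=c^\top$ we get $c^\top Y=0$. Equation~\eqref{e:G} extends to the half-plane. Inserting it in $DY=X(DG)X$ and using $X\phi=c$ gives~\eqref{e:Y}. Since $Y=\sum_{i,j}Y_{ij}v_ie_j^\top$, this implies~\eqref{e:Yij}.

On the real line we have $I-YY^*=X\phi\phi^*X^*=cc^\top$. Thus the rows of $(Y_{ij})$ are orthonormal, and this alone implies~\eqref{e:tri}. Indeed, assume~\eqref{e:tri} for all rows $l<i$. Orthogonality of rows $i$ and $l$ gives $|Y_{i,l-1}|\lesssim\sigma$. So all entries of row $i$ other than $Y_{i,i-1}$ are $O(\sigma)$. As this row has length one, \eqref{e:tri} holds for it too.
\end{proof}

To estimate $F$ we need a bound on $\phi$. We obtain it without any smallness assumption, by descending from $\ri\infty$ to the real line.

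\begin{lemma}\label{l:upper}
We have $G(\ri y)\to I$ as $y\to\infty$, and
\[
\norm{\phi}_\ul+\norm{u}_\ul\lesssim1+\delta,\qquad \norm{\phi}_\infty\lesssim(1+\delta)^2.
\]
\end{lemma}

\begin{proof}
Let $Q(y)^2=\sup_x\mathsf P_{x+\ri y}[|\phi|^2]$. This function is bounded. The semigroup property and a pointwise comparison of Poisson kernels give
\begin{equation}\label{e:harnack}
Q(y')^2\leq Q(y)^2\leq\frac{y'}{y}\,Q(y')^2,\qquad 0<y\leq y'.
\end{equation}
In particular, $Q$ is continuous. Suppose $|h|\leq|r||\phi|$. The Cauchy formula and the Cauchy--Schwarz inequality yield
\[
|(\Pi h)'(z)|\leq\frac{1}{2y}\mathsf P_z[|h|]\lesssim\delta Q(y)y^{-3/2}.
\]
Integrating from $z$ to $\ri\infty$ and using $|X|\leq2$, we find $|F(x+\ri y)|\lesssim\delta Q(y)y^{-1/2}$.

On vertical lines, \eqref{e:Yij} reads $\partial_yY_{ij}+(\mu_i-\lambda_j)Y_{ij}=-F_{ij}$. If $\mu_i>\lambda_j$ we integrate upward from height $y$. If $\mu_i<\lambda_j$ we integrate downward from infinity. As $|Y_{ij}|\leq1$, there are constants $C_1,\epsilon>0$ such that
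\[
|Y(x+\ri(y+y'))|\leq C_1\re^{-\epsilon y'}+C_1\delta Q(y)y^{-1/2},\qquad y,y'>0.
\]
This shows that $G(\ri y)\to I$.

Fix $y_0\geq1$ with $C_1\re^{-\epsilon y_0}\leq\frac14$. Let $y_*$ be the smallest $y\geq y_0$ with $C_1\delta Q(y)y^{-1/2}\leq\frac14$. At height $y_*+y_0$ we have $|Y|\leq\frac12$, so $|G|\leq2$. Taking the trace in~\eqref{e:pos} and using~\eqref{e:harnack}, we get $Q(y_*)^2\leq6(N+1)$. By minimality, either $y_*=y_0$ or $y_*=16C_1^2\delta^2Q(y_*)^2$. In both cases $y_*\lesssim1+\delta^2$. Therefore
\[
\norm{\phi}_\ul^2\lesssim Q(1)^2\leq y_*Q(y_*)^2\lesssim1+\delta^2.
\]
The bound on $u$ follows from~\eqref{e:defs}.

Finally, let $\chi\in C_c^\infty(\RR)$ equal $1$ near $0$. For $K\geq1$ put $n_K(\xi)=\mathbf 1_{\xi>0}(1-\chi(\xi/K))/\xi$. The frequencies of $\phi$ are nonnegative and those of $g^*$ are nonpositive. So~\eqref{e:phi} gives
\[
\phi=\chi(D/K)\phi+n_K(D)\big((\Lambda+u)\phi+r\big).
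\]
The kernel of $n_K(D)$ is $\check n_1(Kx)$, where $\check n_1$ lies in $L^2$ and decays rapidly at infinity. Thus $n_K(D)$ maps $L^2_\ul$ to $L^\infty$ with norm $O(K^{-1/2})$. Likewise, $\chi(D/K)$ does so with norm $O(K^{1/2})$. Hence
\[
\norm{\phi}_\infty\lesssim K^{1/2}(1+\delta)+K^{-1/2}\big((1+\delta)\norm{\phi}_\infty+\delta\big).
\]
We conclude by taking $K$ to be a large multiple of $(1+\delta)^2$.
\end{proof}

We can now carry out the amplitude-phase decomposition.

\begin{proposition}\label{p:polar}
We have $\norm{F}_2+\norm{\sigma}_{H^1}\lesssim\delta(1+\delta)^2$. Moreover, there is $\theta\in H^1_{\mathrm{loc}}(\RR,\RR^N)$ with
\[
\norm{u-\cV(\theta)}_2+\norm{\theta'-k}_2\lesssim\delta(1+\delta)^4.
\]
In particular, if $r=0$ then $u=\cV(k\,\cdot+\vartheta)$ for some $\vartheta\in\RR^N$.
\end{proposition}

\begin{proof}
Put $\delta_1=\delta(1+\delta)^2$. The entries of $F$ lie in $L^2_+$, and $\norm{F}_2\lesssim\delta_1$ by Lemma~\ref{l:upper}. If $j\geq i$, then $\lambda_j>\mu_i$, so $D-\mu_i+\lambda_j\colon H^1_+\to L^2_+$ is invertible. The homogeneous solution $\re^{\ri(\mu_i-\lambda_j)z}$ is unbounded in the upper half-plane. Hence $Y_{ij}=(D-\mu_i+\lambda_j)^{-1}F_{ij}$, which gives $\norm{\sigma}_{H^1}\lesssim\delta_1$.

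Call an interval $[n,n+1]$, $n\in\mathbb Z$, \emph{good} if $|Y_{i,i-1}|\geq\frac12$ on it for all $i$, and \emph{bad} otherwise. By~\eqref{e:tri}, we have $\sup\sigma\gtrsim1$ on each bad interval. So there are at most $O(\delta_1^2)$ of them. On each maximal run of good intervals we write
\[
Y_{i,i-1}=\re^{\rho_i+\ri\theta_i}
\]
with continuous real $\rho_i$ and $\theta_i$. There, \eqref{e:Yij} and~\eqref{e:tri} give
\[
|\theta_i'-k_i|\leq2|F_{i,i-1}|,\qquad |Y-Y_0(\theta)|\lesssim\sigma.
\]
Across each run of bad intervals we interpolate $\theta_i-k_ix$ linearly, choosing the branches so that its increment is at most $2\pi$ in modulus. Altogether,
\[
\norm{\theta'-k}_2+\norm{Y-Y_0(\theta)}_2\lesssim\delta_1.
\]
By~\eqref{e:V}, \eqref{e:defs}, and the resolvent identity,
\[
u-\cV(\theta)=-2\Real\big(\ell G_0(\theta)(Y-Y_0(\theta))\phi+s\big).
\]
The bound on $\norm{\phi}_\infty$ completes the proof.
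\end{proof}

\section{Proof of the orbital stability result}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Lemmas~\ref{l:cons} and~\ref{l:adm} and Proposition~\ref{p:polar} give~\eqref{e:mod} for $t\in[0,T)$. For $|x-x_*|\leq R$ we have
\[
|\theta(x)-\theta(x_*)-k(x-x_*)|\leq\sqrt R\,\norm{\theta'-k}_2.
\]
Since $\cV$ is Lipschitz, \eqref{e:orb} follows. By Proposition~\ref{p:local} and~\eqref{e:defs}, it remains to prove
\begin{equation}\label{e:unif}
\sup_{0\leq t<T}\big(\norm{G(t)}_{W^{1,\infty}(\RR)}+\norm{r(t)}_{H^2}\big)<\infty.
\end{equation}
In the rest of the proof, bounds are uniform in $t$ but may depend on $q_0$.

By Lemma~\ref{l:upper}, the norms $\norm{\phi}_\infty$ and $\norm{u}_\ul$ are bounded. The inequality $\norm{uf}_2\lesssim\norm{u}_\ul\norm{f}_2^{1/2}\norm{f}_{H^1}^{1/2}$ then shows that $\norm{f}_2+\norm{L_uf}_2$ controls $\norm{f}_{H^1}$ on $H^1_+$. By Lemma~\ref{l:cons}, both $r$ and $L_ur$ are bounded in $H^1$. Hence $u$ is bounded in $L^\infty$.

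At a point where $\sigma$ is small, $Y$ is close to some $Y_0(\theta)$ by~\eqref{e:tri}, so $G$ is bounded there. Since $\norm{\sigma}_2$ is bounded, every real point lies within bounded distance of such a point. Equation~\eqref{e:G} can be written as
\begin{equation}\label{e:Glin}
DG=[\Lambda,G]-\phi\ell(G-I)+\big\{\Pi(r\phi^*-\phi r^*)-\phi\,\Pi(s\phi^*)\big\}.
\end{equation}
We view this as a linear equation for $G$ with bounded coefficients. The term in braces is bounded in $L^2$. By Gronwall's inequality, $G$ is bounded in $L^\infty$.

It follows that $G_x$, $\phi_x$, and $u_x$ are bounded in $L^\infty+L^2$. Then $Dr=L_ur+\Pi(ur)$ is bounded in $H^1$, so $r$ is bounded in $H^2$. Also $r\phi^*$ is bounded in $H^1$, so the term in braces is bounded in $L^\infty$. Now~\eqref{e:Glin} bounds $G_x$ in $L^\infty$, and~\eqref{e:unif} is proved.
\end{proof}

\section{Spectral analysis}\label{s:spec}

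Let $(G,r)$ be admissible with potential $u$, and let $\nu\in\RR$. Let $\psi$ be a function in $H^1_+$, or a column of such functions, with $L_u\psi=\nu\psi$. Put
\[
\alpha=\Pi(\psi\phi^*),\qquad\beta=\Pi(\phi\psi^*),\qquad\kappa=\Pi(\psi\psi^*),\qquad p=\Pi(u\psi^*).
\]
All entries lie in $H^1_+$. By~\eqref{e:defs} and~\eqref{e:alg},
\begin{equation}\label{e:constr}
\alpha c=\psi,\qquad c^\top\beta=0,\qquad p=-\ell\beta-\Pi(s\psi^*).
\end{equation}
The eigenvalue equation reads $D\psi=(\nu+u)\psi-p^*$. Differentiating products and projecting, as in Lemma~\ref{l:adm}, we obtain
\begin{equation}\label{e:abk}
\begin{aligned}
D\alpha&=\alpha(\nu-\Lambda)+\psi g-\Pi(\psi r^*),\\
D\beta&=(\Lambda-\nu)\beta+\phi p+\Pi(r\psi^*),\\
D\kappa&=\psi p.
\end{aligned}
\end{equation}
We first read off these equations at $\ri\infty$.

\begin{lemma}\label{l:Wu}
Let $\psi\neq0$ be scalar. Assume either that $\nu\notin\partial\Gamma$, or that $y\alpha(\ri y)$ and $y\beta(\ri y)$ converge as $y\to\infty$. Then $\nu\in\Gamma$, the eigenvalue $\nu$ is simple, and
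\begin{equation}\label{e:Wu}
2\pi M(\nu)\norm{\psi}_2^2=\big|w(\nu)^\top\rho\big|^2,\qquad\text{where }\rho=\int_\RR r\bar\psi\dd x.
\end{equation}
\end{lemma}

\begin{proof}
For $h\in L^1\cap L^2$, the Cauchy formula shows that $2\pi y\,\Pi h(\ri y)$ and $2\pi y^2D\Pi h(\ri y)$ both tend to $\int h$. By Lemma~\ref{l:upper}, we have $\phi(\ri y)\to c$ and $g(\ri y)\to0$.

We use the following consequence of the roughness of exponential dichotomies~\cite{Cop}. Let $f'=B(y)f+h(y)$, where $h$ converges and $B$ converges to a matrix without purely imaginary eigenvalues. If $f$ grows at most polynomially, then $f$ converges. By~\eqref{e:constr} and~\eqref{e:abk}, the functions $y\alpha(\ri y)$ and $y\beta(\ri y)\in c^\perp$ solve systems of this form. The limiting matrices have the eigenvalues $\lambda_j-\nu$ and $\nu-\mu_i$, respectively. So the first assumption implies the second.

Let $\alpha_1,\beta_1,\psi_1,p_1$ be the limits of $2\pi y$ times $\alpha,\beta,\psi,p$ along the imaginary axis. By~\eqref{e:abk}, $y\partial_y\alpha$ and $y\partial_y\beta$ converge. Their limits vanish, since $\alpha$ and $\beta$ are bounded. Thus
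\[
\alpha_1(\nu-\Lambda)=\rho^*,\qquad(\Lambda-\nu)\beta_1+cp_1+\rho=0,\qquad\psi_1p_1=2\pi\norm{\psi}_2^2.
\]
Hence $p_1\neq0$ and $(\Lambda-\nu)(\alpha_1^*-\beta_1)=cp_1$. No entry of $c$ vanishes, so $\nu$ is none of the $\lambda_j$. Using~\eqref{e:constr}, we find
\[
\bar\psi_1=M(\nu)p_1\qquad\text{and}\qquad\bar\psi_1=-w(\nu)^\top\rho.
\]
Therefore $M(\nu)|p_1|^2=2\pi\norm{\psi}_2^2$. This gives $\nu\in\Gamma$ and~\eqref{e:Wu}. Since $\nu\notin\partial\Gamma$, identity~\eqref{e:Wu} holds on the whole eigenspace. So the antilinear functional $\psi\mapsto w(\nu)^\top\rho$ is injective on it, and $\nu$ is simple.
\end{proof}

Next, we show that eigenfunctions with eigenvalue in a gap cannot spread out.

\begin{lemma}\label{l:spread}
Let $\nu\in\Gamma$, and let $\psi$ be scalar with $\norm{\psi}_2=1$. Then $\norm{\psi}_\infty\geq\epsilon$, where $\epsilon>0$ depends only on~\eqref{e:edges}, on $\nu$, and on an upper bound for $\norm{G}_{W^{1,\infty}}+\norm{r}_{H^1}$.
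\end{lemma}

\begin{proof}
In this proof, constants may depend on the quantities just listed. Put
\[
\hat\alpha=\alpha X,\qquad\hat\beta=X\beta,\qquad\tau=\norm{\psi}_\infty+\norm{\alpha}_\infty+\norm{\beta}_\infty.
\]
By~\eqref{e:Y} we have $DX=AX-X\Lambda+c\ell-F$. Together with~\eqref{e:abk}, this gives
\begin{align*}
D\hat\alpha&=\hat\alpha(\nu-\Lambda)-\alpha F-\big(\psi\,\Pi(s\phi^*)+\Pi(\psi r^*)\big)X,\\
D\hat\beta&=(A-\nu)\hat\beta-F\beta-c\,\Pi(s\bar\psi)+X\,\Pi(r\bar\psi).
\end{align*}
On each right-hand side, all terms but the first are $O(\tau)$ in $L^2$. Note that $c^\top\hat\beta=0$. Choose $l$ with $\mu_l<\nu<\lambda_l$, where $\mu_0=-\infty$. Since $D\geq0$ on $L^2_+$, we obtain
\[
\norm{\hat\alpha e_j}_2\lesssim\tau\quad(j\geq l),\qquad\norm{v_i^\top\hat\beta}_2\lesssim\tau\quad(1\leq i\leq l).
\]
On the real line we have $\phi\bar\psi=\beta+\alpha^*$ and, by~\eqref{e:alg}, $XG^*=c\phi^*-Y$. Multiplying the first identity by $v_i^\top X$ yields $v_i^\top\hat\beta=v_i^\top Y\hat\alpha^*$. By~\eqref{e:tri}, it follows that
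\[
|\hat\alpha e_{i-1}|\lesssim|v_i^\top\hat\beta|+\sigma\tau.
\]
This bounds the remaining entries of $\hat\alpha$. As $\psi=\hat\alpha\phi$, we conclude that $1\lesssim\norm{\hat\alpha}_2\lesssim\tau$.

Finally, $\psi$, $\alpha$, and $\beta$ are bounded in $H^1$. Their $L^4$-norms are $O(\norm{\psi}_\infty^{1/2})$, because $\Pi$ is bounded on $L^4$. The inequality $\norm{f}_\infty^3\lesssim\norm{f}_4^2\norm{f'}_2$ gives $\tau^3\lesssim\norm{\psi}_\infty$.
\end{proof}

The last result of this section identifies the solitons.

\begin{proposition}\label{p:rigid}
Let $(G,r)$ be admissible with $r\neq0$ and $L_ur=\nu r$. Then $\nu\in\Gamma$, and $u=\cS_\nu(\cdot\,;x_0,\vartheta)$ for some $x_0\in\RR$ and $\vartheta\in\RR^N$.
\end{proposition}

\begin{proof}
\emph{Step 1: an exact linear equation.} Let the entries of the column $\psi$ form an orthonormal basis of the span of the entries of $r$. Then $r=\rho\psi$ with $\rho=\int r\psi^*$. Define
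\[
\bG=\begin{pmatrix}G&\beta\\ \alpha&\kappa\end{pmatrix},\qquad
\bL=\begin{pmatrix}\Lambda&\rho\\0&\nu I\end{pmatrix},\qquad
J=\begin{pmatrix}I&0\\0&0\end{pmatrix},\qquad
\bc=\begin{pmatrix}c\\0\end{pmatrix}.
\]
Then $\bG\bc$ is the column with blocks $\phi$ and $\psi$, and $(g,p)=-\bc^*\bL(\bG-J)$. Definition~\ref{d:adm}, \eqref{e:constr}, and~\eqref{e:abk} give
\begin{equation}\label{e:big}
\begin{gathered}
D\bG=\bL\bG-\bG\bL^*-\bG\bc\bc^*\bL(\bG-J),\qquad\bc^*\bG=\bc^*J,\\
\bG+\bG^*-J=\bG\bc\bc^*\bG^*,\qquad u=-2\Real(\bc^*\bL\bG\bc)-m,
\end{gathered}
\end{equation}
where the second line holds on $\RR$. Take Poisson integrals in the third identity. Since the entries of $\psi$ are linearly independent, $\bG+\bG^*$ is positive definite in the upper half-plane. So $Z=\bG^{-1}$ exists there and has positive real part. By the Herglotz representation, $Z(\ri y)=O(y)$ as $y\to\infty$. Moreover,
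\begin{equation}\label{e:Z}
DZ=\bL^*Z-Z\bL+\bc\bc^*\bL(I-JZ).
\end{equation}
The matrices $\bL$ and $\bL^*-\bc\bc^*\bL J$ are block triangular with real spectrum. Hence the entries of $Z$ are finite linear combinations of terms $z^n\re^{\ri\xi z}$ with $\xi\in\RR$. The growth bound excludes $\xi<0$. By continuity, $Z=\bG^{-1}$ also on $\RR$, and there
\begin{equation}\label{e:Zalg}
\bc^*JZ=\bc^*,\qquad Z+Z^*-ZJZ^*=\bc\bc^*.
\end{equation}

\emph{Step 2: the eigenvalue.} By Step 1, $Z(\ri y)$ is a polynomial in $y$ up to exponentially small terms. Since $\bG$ is bounded, $|\det Z|$ is bounded from below. So $\bG(\ri y)$ is a rational function up to exponentially small terms. As $\alpha(\ri y)$ and $\beta(\ri y)$ tend to zero, $y\alpha(\ri y)$ and $y\beta(\ri y)$ converge. Lemma~\ref{l:Wu}, applied to one entry of $\psi$, shows that $\nu\in\Gamma$ and that $\psi$ is scalar. After multiplying $\psi$ by a unimodular constant, we have
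\[
w(\nu)^\top\rho=-\gamma,\qquad\gamma=\sqrt{2\pi M(\nu)}.
\]

\emph{Step 3: the profile.} Let $B=\left(\begin{smallmatrix}I&(\Lambda-\nu)^{-1}\rho\\0&1\end{smallmatrix}\right)$. We replace $\bG$, $\bL$, and $\bc^*$ by $B\bG B^*$, $B\bL B^{-1}$, and $\bc^*B^{-1}$. Since $BJB^*=J$, this preserves \eqref{e:big}--\eqref{e:Zalg} and the absence of negative frequencies in $Z$. Now $\bL=\diag(\Lambda,\nu)$ and $\bc^*=(c^\top,\gamma)$.

Put $d=w(\nu)/M(\nu)$, so that $c^\top d=1$ and $\ell d=\nu+1/M(\nu)$. We parametrize
\[
Z=\begin{pmatrix}I-W&\gamma d+\eta_1\\-\gamma d^\top W+\eta_2&\zeta\end{pmatrix}.
\]
Then~\eqref{e:Zalg} becomes
\[
c^\top W=0,\quad c^\top\eta_1=0,\quad WW^*=I-cc^\top,\quad\eta_1+W\eta_2^*=0,\quad2\Real\zeta=\gamma^2+|\eta_2-\gamma d^\top W|^2,
\]
and~\eqref{e:Z} becomes
\[
DW=AW-W\Lambda,\quad D\eta_1=(A-\nu)\eta_1,\quad D\eta_2=\eta_2(\nu-\Lambda),\quad D\zeta=-2\pi-\gamma\ell\eta_1.
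\]
The entries $v_i^\top We_j$ with $j\geq i$ have negative frequency, so they vanish. The argument for~\eqref{e:tri} then gives $W=Y_0(kx+\vartheta)$ for some $\vartheta$.

Let $\mu_l<\nu<\lambda_l$ as before. For the same reason, $v_i^\top\eta_1=0$ for $i\leq l$ and $\eta_2e_j=0$ for $j\geq l$. The relation $\eta_1+W\eta_2^*=0$ gives $|v_i^\top\eta_1|=|\eta_2e_{i-1}|$ for all $i$. Hence $\eta_1=0$ and $\eta_2=0$. It follows that $\zeta=-2\pi\ri(x-x_0)+\frac12\gamma^2|d|^2$ for some $x_0\in\RR$. Taking the Schur complement, we obtain
\[
\det Z=\det(I-W)\Big(-2\pi\ri(x-x_0)+\gamma^2d^\top\big(G_0(kx+\vartheta)-\tfrac12I\big)d\Big),
\]
and this does not vanish on $\RR$. Finally, \eqref{e:Z} gives $D\log\det Z=\tr(\bG\,DZ)=\bc^*\bL\bG\bc+m$. Therefore $u=m-2\Imag\partial_x\log\det Z$, which is~\eqref{e:soliton}.
\end{proof}

\section{Proof of the soliton resolution result}\label{s:res}

We return to the global solution $u(t)$ and abbreviate $L_0=L_{u(0)}$. The following lemma shows that an observer moving at speed $-2\nu$ eventually sees only the eigenspace of $L_0$ at $\nu$.

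\begin{lemma}\label{l:prop}
Let $t_n\to\infty$ and $-x_n/(2t_n)\to\nu\in[-\infty,\infty]$. Let $f\in L^2_+$. If $\nu$ is finite, assume that $f\perp\ker(L_0-\nu)$. Then $(S(t_n)f)(x_n+\cdot)\to0$ weakly in $L^2$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of functions with Fourier transform in $C_c^\infty(0,\infty)$. It is a core for $L_0$. We claim that
\begin{equation}\label{e:gal}
xS(t)h=S(t)(x-2tL_0)h,\qquad h\in\mathcal D.
\end{equation}
To prove this, we approximate $x$ by
\[
\chi_\epsilon(x)=\frac{x}{1-\ri\epsilon x}=\frac\ri\epsilon+\frac{\epsilon^{-2}}{x+\ri/\epsilon}\in\cA_+.
\]
A direct computation gives
\[
[P_u,\chi_\epsilon]=-\ri\chi_\epsilon''+2\chi_\epsilon'L_u-2\partial_x[T_b,\chi_\epsilon].
\]
Let $\varphi\in H^\infty_+$ and $\varphi_-=(1-\Pi)(b\varphi)$. The function $\varphi_-$ lies in the Hardy space of the lower half-plane, and
\[
[T_b,\chi_\epsilon]\varphi=\Pi(\chi_\epsilon\varphi_-)=\frac{\epsilon^{-2}\varphi_-(-\ri/\epsilon)}{x+\ri/\epsilon}.
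\]
The $L^2$-norm of the derivative of this function is a constant times $\epsilon^{-1/2}|\varphi_-(-\ri/\epsilon)|$. This quantity is $O(\norm{\varphi_-}_2)$, and by density it tends to zero as $\epsilon\to0$. Moreover, $\chi_\epsilon'\to1$ boundedly and $\chi_\epsilon''\to0$ uniformly. Hence $[P_u,\chi_\epsilon]\varphi\to2L_u\varphi$ in $L^2$, with a uniform bound in terms of $\norm{\varphi}_{H^1}$. We may thus let $\epsilon\to0$ in Duhamel's formula
\[
\chi_\epsilon S(t)h=S(t)(\chi_\epsilon h)-\int_0^tS(t)S(t')^{-1}[P_{u(t')},\chi_\epsilon]S(t')h\dd t'.
\]
By~\eqref{e:inter}, the limit is~\eqref{e:gal}.

Fix $z$ in the upper half-plane. Put $z_n=x_n+z$ and $h_n=(x-2t_nL_0-z_n)h$. By~\eqref{e:gal}, we have $S(t_n)h_n=(x-z_n)S(t_n)h$. So the holomorphic extension of $S(t_n)h_n$ vanishes at $z_n$. For every scalar $\epsilon_n$ we therefore have
\[
|(S(t_n)f)(z_n)|\lesssim(\Imag z)^{-1/2}\norm{f+\epsilon_nh_n}_2.
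\]
If $\nu$ is finite, take $f=(L_0-\nu)h$ and $\epsilon_n=1/(2t_n)$. If $\nu$ is infinite, take $f=h$ and $\epsilon_n=1/z_n$. In both cases the right-hand side tends to zero. These functions $f$ are dense in $\ker(L_0-\nu)^\perp$ and in $L^2_+$, respectively. The lemma follows, since a bounded sequence in $L^2_+$ that tends to zero at each point of the half-plane tends to zero weakly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:res}]
By Lemma~\ref{l:Wu} at time zero, each $\nu\in\cP$ is simple. Let $\psi_\nu$ be a normalized eigenfunction and put $\rho_\nu=\int r(0)\bar\psi_\nu$. Since $|w(\nu)|^2=M'(\nu)$, identity~\eqref{e:Wu} gives
\[
|\rho_\nu|^2\geq\frac{2\pi M(\nu)}{M'(\nu)}\geq\frac{2\pi}{2N+1}\dist(\nu,\partial\Gamma).
\]
Bessel's inequality and Lemma~\ref{l:cons} yield~\eqref{e:LT}.

Next, we describe the limits along arbitrary sequences $t_n\to\infty$ and $x_n\in\RR$. By~\eqref{e:unif}, we may pass to a subsequence such that
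\[
-\frac{x_n}{2t_n}\to\nu_*\in[-\infty,\infty],\qquad(G,r,u)(x_n+\cdot,t_n)\to(G_\infty,r_\infty,u_\infty)
\]
locally uniformly. The translates of $r\phi^*$ are bounded in $L^2$, so they converge weakly, and so do their images under $\Pi$. The Poisson integrals of the translates of $G$ converge too. Hence $(G_\infty,r_\infty)$ is admissible with potential $u_\infty$.

If $f\in\ker(L_0-\nu)$, then $S(t)f\in\ker(L_{u(t)}-\nu)$, and $S(t)f$ is bounded in $H^1$. Every weak limit point of $(S(t_n)f)(x_n+\cdot)$ is thus a locally uniform limit point, and it lies in $\ker(L_{u_\infty}-\nu)$. Recall that $r(t)=S(t)r(0)$. Lemma~\ref{l:prop} shows that $r_\infty=0$ unless $\nu_*$ is an eigenvalue of $L_0$, and in that case $L_{u_\infty}r_\infty=\nu_*r_\infty$. By Proposition~\ref{p:rigid}, we can have $r_\infty\neq0$ only if $\nu_*\in\Gamma$. Along a further subsequence we therefore obtain
\begin{equation}\label{e:rlimit}
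r_\infty=\begin{cases}0,&\nu_*\notin\cP,\\ \rho_{\nu_*}\psi_\infty,&\nu_*\in\cP,\end{cases}
\end{equation}
where $\psi_\infty$ is the weak limit of $(S(t_n)\psi_{\nu_*})(x_n+\cdot)$.

For $\nu\in\cP$, let $x_\nu(t)$ be a point at which $|S(t)\psi_\nu|$ attains its maximum on $\RR$. By Lemma~\ref{l:spread} and~\eqref{e:unif}, this maximum is bounded from below uniformly in $t$.

Suppose that $x_n-x_\nu(t_n)$ is bounded. Then no subsequence of $(S(t_n)\psi_\nu)(x_n+\cdot)$ tends to zero weakly. As $\psi_\nu$ is orthogonal to all other eigenspaces, Lemma~\ref{l:prop} forces $\nu_*=\nu$. Since $(t_n)$ was arbitrary, this proves $x_\nu(t)/t\to-2\nu$. Moreover, $r_\infty=\rho_\nu\psi_\infty\neq0$. Proposition~\ref{p:rigid} gives $u_\infty=\cS_\nu(\cdot\,;x_0,\vartheta)$, which is the second assertion.

In the same situation, we apply~\eqref{e:Wu} first to the limit and then at time zero. This gives
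\[
2\pi M(\nu)\norm{\psi_\infty}_2^2=|w(\nu)^\top\rho_\nu|^2\norm{\psi_\infty}_2^4=2\pi M(\nu)\norm{\psi_\infty}_2^4.
\]
So $\norm{\psi_\infty}_2=1$, and the convergence to $\psi_\infty$ is strong. Thus, for every sequence $t_n\to\infty$, the functions $(S(t_n)\psi_\nu)(x_\nu(t_n)+\cdot)$ form a precompact set in $L^2(\RR)$.

Finally, suppose that $|x_n-x_\nu(t_n)|\to\infty$ for all $\nu\in\cP$. By the precompactness just shown, $(S(t_n)\psi_\nu)(x_n+\cdot)$ tends to zero weakly for each $\nu\in\cP$. Hence $r_\infty=0$ by~\eqref{e:rlimit}, and Proposition~\ref{p:polar} gives $u_\infty=\cV(k\,\cdot+\vartheta)$.
\end{proof}

\end{document}
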